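\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amssymb}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LO}{\mathcal{L}_{\mathcal{O}}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}

\title{Valued modules and the Ax--Kochen axioms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

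\begin{document}
\sloppy
\begin{abstract}
We study henselian defectless fields of characteristic $p$ with residue field $\F_p$ and value group a $\Z$-group. As valued modules they are classified by Brauer groups, and every value of the invariants occurs. As fields they can interpret arithmetic, so their theory is hereditarily undecidable.
\end{abstract}
\maketitle

\section{Introduction}

A henselian valued field $(L,v)$ is \emph{defectless} if every finite extension $L'$ satisfies
$$[L':L]=(vL':vL)\,[L'v:Lv].$$
Ax and Kochen, and independently Ershov, axiomatized $\Q_p$ by henselianity, its residue field, and its value group with the element $v(p)$. All models of these axioms are defectless. In characteristic $p$ the corresponding axioms are the following.

\begin{definition}
Let $T$ be the theory of valued fields $(L,v)$ of characteristic $p$, with a constant $t$, such that
\begin{enumerate}[a.]
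\item $(L,v)$ is henselian and defectless,
\item the residue field is $\F_p$,
\item the value group is a $\Z$-group with least positive element $v(t)$.
\end{enumerate}
\end{definition}

The field $K:=\F_p((t))$ is a model of $T$. So is the henselization $K_0$ of $\F_p(t)$, which embeds in every model. Kuhlmann \cite{Ku01} proved that $T$ is incomplete. Writing $\wp(x)=x^p-x$ and $\OO$ for the valuation ring, he built a model that violates the identity
\begin{equation}\label{kuhl}
L=\wp(L)+tL^p+\dots+t^{p-1}L^p+\OO,
\end{equation}
which holds in $K$. He proposed further axioms on additive polynomials; see \cite{vdDK,AK} and the survey \cite{Ku25}. This led to the study of valued fields as modules over additive polynomials. Onay \cite{On1} obtained Ax--Kochen and Ershov (A-K,E) principles for divisible henselian valued modules. The module $K$ is not divisible. Rohwer \cite{Ro} proved that it is model complete, and Onay \cite{On2} that it is decidable.

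These results on $K$ concern a single completion of $T$. We ask how far $T$ is from being complete, first for modules and then for fields. As far as we know, the other completions have not been described in either language, and it was not known whether $T$ is decidable.

Let $R$ be the ring of additive polynomials over $K_0$. As in \cite{On2}, a model of $T$ is viewed as a valued module in the language
$$\LO:=\{0,+,-,(r)_{r\in R}\}\cup\{\OO\}.$$
A \emph{Galois module} is a finite $\F_p$-vector space with a continuous action of $\Gal(K_0^{\sep}/K_0)$. Let $V$ be a simple one, and let $K'/K_0$ be a finite Galois extension through whose group $G$ the action factors. For $L\models T$ we put
$$b_L(V):=\dim_{\End V}\Bigl(\bigl(\Br(LK')[p]/\Br(K')[p]\bigr)\otimes_{\F_p} V\Bigr)_G\ \in\N\cup\{\infty\}.$$
Here $\Br(\,\cdot\,)[p]$ is the $p$-torsion of the Brauer group, and the subscript denotes coinvariants. The identity \eqref{kuhl} turns out to say that $b_L(\F_p)=0$.

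\medskip
In Section 2 we show that these numbers are all that the module sees. They play the part that the sizes of annihilators play for the divisible modules of \cite{On1}.

\begin{theorem}[A-K,E $\equiv$]\label{ake}
Two models $L,L'$ of $T$ are elementarily equivalent in $\LO$ if and only if $b_L=b_{L'}$. In particular, $L$ is $\LO$-equivalent to $\F_p((t))$ if and only if $\Br(LK')[p]$ has order $p$ for every finite tame Galois extension $K'/K_0$.
\end{theorem}

In Section 3 we construct models. We first show that the invariants satisfy no relation.

\begin{theorem}\label{real}
Every function from the isomorphism classes of simple Galois modules to $\N\cup\{\infty\}$ is $b_L$ for some countable $L\models T$.
\end{theorem}

Hence $T$ has $2^{\aleph_0}$ completions, and its set of $\LO$-consequences is decidable (Corollary \ref{cor}). We then bring back multiplication and prove our main theorem. It shows that the Ax--Kochen axioms, which are complete and decidable in mixed characteristic, allow arbitrary complexity in characteristic $p$.

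\begin{theorem}\label{wild}
For every $X\subseteq\N$ there is a countable $L\models T$ that interprets $(\N,+,\cdot,X)$ with parameters. Moreover, $L$ has the same existential theory as $\F_p((t))$ in the language of rings with $t$. Consequently $T$ and all its subtheories are undecidable.
\end{theorem}

For example, the theory of henselian defectless fields of characteristic $p$ with residue field $\F_p$ is undecidable. The models of Theorem \ref{wild} violate \eqref{kuhl}. We do \emph{not} settle whether the field $\F_p((t))$ itself is decidable.

Several ingredients come from earlier work. The normal form in Lemma \ref{normal} follows \cite{vdDK}, and the elimination in Lemma \ref{small} follows \cite{DDP,On2}. Killing Brauer classes one at a time is the idea of Merkurjev's constructions of fields with prescribed $u$-invariant. Defining a coarsening from an equation with no best approximate solution is done for Artin--Schreier defect in \cite{KRS}.

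\section{Valued modules}

Throughout this section $L\models T$. Since $L$ is defectless, $t$ is a $p$-basis of $L$. That is, each $x\in L$ is uniquely of the form
$$x=\sum_{i<p}t^i\lambda_i(x)^p .$$
The same holds in every separable algebraic extension of $L$. Comparing ramification indices and residue degrees shows that $L$ is linearly disjoint from every finite extension of $K_0$.

\begin{nota}
Let $w$ be the coarsening of $v$ with valuation ring $\OO_w=\OO[1/t]$ and maximal ideal $\nn=\bigcap_n t^n\OO$. It is henselian and trivial on $K_0$, and $w(x)=p\min_i w(\lambda_i(x))$. The module of \emph{polar parts} is $\PP=\PP_L:=L/\OO_w$. Both $R$ and the $\lambda_i$ act on $\nn$, $\OO_w$ and $\PP$.

For a vector or matrix $z$, we write $w(z)$ for the least value of an entry, and $z^{(p)}$ for the entrywise $p$-th power. An \emph{additive map} is a tuple of additive polynomials over $K_0$ in several variables.
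\end{nota}

\subsection{Cartier operators and Brauer groups}

A \emph{Cartier space} is a finite dimensional $K_0$-vector space $M$ with an additive operator $C$ such that $C(a^pm)=aC(m)$. In a basis, $C(y)=\lambda_0(Ay)$ for a unique matrix $A$ over $K_0$. The same formula defines $C$ on $N\otimes_{K_0}M$ for $N=L$, $\OO_w$ or $\PP$. We put
$$H(N,M):=\operatorname{coker}\,(1-C\colon N\otimes M\to N\otimes M).$$
If $w(y)<0$ then $w(Cy)>w(y)$. Hence $1-C$ is injective on $\PP\otimes M$, and by the snake lemma $H(\PP,\,\cdot\,)$ is an exact functor.

For a Galois module $V$, let $M_V$ be the space of Galois invariants of $K_0^{\sep}\otimes_{\F_p}V$, with $C=\lambda_0\otimes1$. By Galois descent $V\mapsto M_V$ is exact. We write $H(N,V)$ for $H(N,M_V)$.

\begin{lem}\label{katz}
\begin{enumerate}
\item The Cartier spaces whose matrix is invertible are, up to isomorphism, exactly the $M_V$.
\item The $C$-stable subspaces of $M_V$ are the $M_{V'}$ for the submodules $V'\subseteq V$.
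\end{enumerate}
\end{lem}
\begin{proof}
(1) Over $K_0^{\sep}$, the matrix of $M_V$ becomes the identity after a change of basis, so it is invertible. Conversely, let $A$ be invertible of size $m$, and let $V$ be the set of solutions of $z^{(p)}=Az$ in $(K_0^{\sep})^m$. By Lang's theorem (see \cite[4.1.1]{Ka}), $K_0^{\sep}\otimes V=(K_0^{\sep})^m$. For $z\in V$ and a scalar $a$, we have $\lambda_0(Aaz)=\lambda_0(a)z$.

(2) Let $U\subseteq K_0^{\sep}\otimes V$ be the span of a $C$-stable subspace. It is stable under $\lambda_0\otimes 1$ and scalars, hence under all the $\lambda_i\otimes1$. So $U$ is contained in the span of its image under Frobenius, and the two spaces have the same dimension. Thus $U$ is defined over $\F_p$. It is also Galois stable.
\end{proof}

\begin{lem}\label{seq}
For each Galois module $V$, the group $H(K_0,V)$ is finite and the sequence
$$0\to H(K_0,V)\to H(L,V)\to H(\PP,V)\to0$$
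is exact.
\end{lem}
\begin{proof}
By the snake lemma we have this sequence with $\OO_w$ in place of $K_0$. Let $A$ be the matrix of $M_V$, of size $m$. For $y=A^{-1}z^{(p)}$ we have $(1-C)y=A^{-1}z^{(p)}-z$. So by Hensel's lemma there is an $n$ such that the image of $1-C$ contains $t^n\OO^m$, both over $L$ and over $K_0$.

Now $\OO_w=K_0+t^k\OO$ for all $k$. This shows that $H(K_0,V)\to H(\OO_w,V)$ is onto. To see that it is injective, let $b=(1-C)y$ with $b\in K_0^m$ and $y\in\OO_w^m$. Choose $y_0\in K_0^m$ so close to $y$ that $b-(1-C)y_0\in t^n\OO^m$. This element lies in $(1-C)K_0^m$, and so does $b$.

Finally, each $b\in K_0^m$ has the same class as every $C^jb$. For large $j$, the latter lies in a ball $t^{-c}\OO^m$ that does not depend on $b$. So $H(K_0,V)$ is finite.
\end{proof}

\begin{fact}[{\cite[Theorem 9.2.4]{GS}}]\label{brauer}
If $t$ is a $p$-basis of a field $E$, the cyclic algebras $[a,t)$ give an isomorphism
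$$E/(1-\lambda_0)E=E\Big/\Bigl(\wp(E)+\sum_{0<i<p}t^iE^p\Bigr)\ \cong\ \Br(E)[p].$$
\end{fact}

\begin{lem}\label{inv}
If the action on $V$ factors through $G=\Gal(K'/K_0)$, then $H(L,V)\cong(\Br(LK')[p]\otimes V)_G$. For simple $V$ we have $b_L(V)=\dim_{\End V}H(\PP,V)$.
\end{lem}
\begin{proof}
We have $L\otimes M_V=(LK'\otimes V)^G$. By the normal basis theorem, $LK'\otimes V$ is an induced $G$-module. So the trace identifies its coinvariants with its invariants, compatibly with $C$. Since coinvariants are right exact, the first claim follows from Fact \ref{brauer}. The second follows by applying the first to $L$ and to $K_0$ and using Lemma \ref{seq}.
\end{proof}

In particular $b_L(V)$ does not depend on $K'$, and \eqref{kuhl} is equivalent to $b_L(\F_p)=0$.

\subsection{Polar parts}

\begin{lem}\label{normal}
For every additive map $A$ there is an additive map $E$, bijective on polar parts for every $L$, such that
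$$A(E(y,z))=A_0(y)+A_1(y),\qquad A_0(y)=\sum_j c_jy_j^q .$$
Here $q$ is a power of $p$, the vectors $c_j$ are linearly independent over $K_0^q$, and $\deg A_1<q$. The map $A_0+A_1$ is injective on polar parts. Consequently every zero of $A$ with coordinates in $\PP$ lifts to a zero of $A$ with coordinates in $L$.
\end{lem}
\begin{proof}
The variables that do not occur in $A$ are put into $z$. Let $c_jy_j^{q_j}$ be the term of highest degree in $y_j$. Suppose that $\sum c_ja_j^{q_j}=0$ with $a_j\in K_0$ not all zero. Choose $k$ with $a_k\ne0$ and $q_k$ maximal. Substitute $a_ky_k$ for $y_k$, and $y_j+a_jy_k^{q_k/q_j}$ for each other $y_j$ with $a_j\neq0$. This lowers the degree in $y_k$ and changes no other degree. So after finitely many steps there is no such relation.

Now let $q=\max q_j$ and substitute $\sum_{i<q/q_j}t^iy_{ji}^{q/q_j}$ for $y_j$. This gives the required form, and all the substitutions are bijective on polar parts.

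The $c_j$ stay independent over the $q$-th powers of the residue field of $w$, because $t$ is a $p$-basis of that field. Hence $w(A_0y)=q\,w(y)$, and this is less than $w(A_1y)$ when $w(y)<0$. This proves injectivity. The zeros of $A$ in $\PP$ are therefore the tuples $E(0,z)$, and $A(E(0,z))=0$ identically.
\end{proof}

We view $\PP$ as an $\LO$-structure with $\OO=0$. A \emph{pair} consists of two positive primitive (p.p.) formulas $\phi$ and $\phi\wedge\psi$ in one variable. Its \emph{index} in a structure is the index of the second subgroup in the first, taken in $\N\cup\{\infty\}$.

\begin{proposition}\label{polar}
For each pair, one of the following holds for all $L$ with $\PP\ne0$.
\begin{enumerate}
\item The index in $\PP$ is infinite.
\item The index in $\PP$ is $\prod_i|H(\PP,V_i)|$, where $V_1,\dots,V_n$ are simple Galois modules.
\end{enumerate}
The alternative that holds, and the list of the $V_i$, depend only on the pair.
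\end{proposition}
\begin{proof}
By Lemma \ref{normal}, every p.p.\ subgroup of a power of $\PP$ is the image of an additive map that depends only on the formula. Write $\phi(\PP)=B(\PP^k)$. The index in question is that of the p.p.\ subgroup $B^{-1}(\psi(\PP))$ in $\PP^k$. So it is the size of the cokernel of a map $A=A_0+A_1\colon\PP^m\to\PP^k$ in the form of Lemma \ref{normal}.

Suppose that some $c\in K_0^k$ is outside the $K_0^q$-span of the $c_j$. Then $(y,u)\mapsto A(y)+cu^q$ is still injective. So the infinite group $\PP$ embeds in the cokernel, and (1) holds.

Otherwise $A_0$ is bijective. If $q=1$, the cokernel is trivial. If $q=p^r>1$, then $A_0^{-1}A=1+\sum_{j=1}^rN_j$, where $N_j$ is defined over $K_0$ and satisfies $N_j(a^{p^j}y)=aN_j(y)$. Thus $N_j(y)=\lambda_0^j(B_jy)$ for some matrix $B_j$ over $K_0$. Consider the map sending $(u_1,\dots,u_r)\in(\PP^m)^r$ to the tuple with entries
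$$u_1+\lambda_0(B_1u_1+u_2)\qquad\text{and}\qquad u_j-\lambda_0(B_ju_1+u_{j+1})\quad(2\le j\le r),$$
where $u_{r+1}=0$. Eliminating $u_r,\dots,u_2$ shows that it has the same cokernel as $A_0^{-1}A$. It is the map $1-C$ of a Cartier space $M$.

The kernel of the matrix of $M$ is a subspace on which $C=0$. By exactness, dividing by it does not change $H(\PP,M)$. Repeating this, we may assume that $M=M_V$, by Lemma \ref{katz}. By exactness again, (2) holds with the composition factors of $V$.
\end{proof}

\subsection{Infinitesimals}

We view $\nn$ as an $\LO$-structure with $\OO=\nn$.

\begin{lem}\label{small}
The index of a pair in $\nn$ is $1$ or $\infty$, and it is the same for all $L$ with $\nn\neq0$.
\end{lem}
\begin{proof}
A \emph{$\lambda$-term} is a term built from addition, $R$ and the $\lambda_i$. Let $A$ be an additive map and $u(x)$ a tuple of $\lambda$-terms. We first show that $\exists y\,(A(y)=u(x))$ is equivalent in $\nn$ to a system of $\lambda$-terms in $x$ being zero, and that this system does not depend on $L$. We use induction on the number of variables $y_j$, and then on $\deg A$. The case $A=0$ is clear.

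Suppose that some equation has a nonzero linear term in some $y_j$. Apply the Euclidean algorithm, subtracting from one equation an additive polynomial applied to another. We reach an equivalent system in which $y_j$ occurs in just one equation, through a separable polynomial. By Hensel's lemma this equation can always be solved for $y_j\in\nn$. So we delete both the equation and $y_j$. If no equation has a linear term, applying the $\lambda_i$ to all equations gives an equivalent system of lower degree.

Thus $\psi$ defines the kernel of a tuple $\Lambda$ of $\lambda$-terms, and the index is $|\Lambda(\phi(\nn))|$. Substituting $x=\sum_{i<q}t^ix_i^q$ for large $q$ turns $\Lambda$ into an additive map. The index is then the size of $B(\ker A'\cap\nn^k)$ for some additive maps $A'$ and $B$.

Let $\mathcal G$ be the Zariski closure of the $K_0^{\sep}$-points of $\ker A'$. It is a smooth $K_0$-group, and it has the same $L$-points as $\ker A'$ because $L/K_0$ is separable \cite[Lemma C.4.1]{CGP}. Its points with coordinates in $\nn$ lie in the identity component $\mathcal G^0$. By Hensel's lemma they are Zariski dense there. So the index is $1$ if $B$ vanishes on $\mathcal G^0$, and it is infinite otherwise.
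\end{proof}

\subsection{The A-K,E principle}

By the Baur--Monk theorem \cite[Appendix A.1]{Ho}, every $\LO$-sentence is equivalent to a boolean combination of lower bounds on indices of pairs.

\begin{proof}[Proof of Theorem \ref{ake}]
The group $H(L,V)$ is a quotient of p.p.\ subgroups. So by Lemmas \ref{seq} and \ref{inv}, the $\LO$-theory of $L$ determines $b_L$.

For the converse we may assume that $L$ is $(2^{\aleph_0})^+$-saturated. Then $\PP$ and $\nn$ are nonzero, and $\OO_w/\nn=K$. Each finitely generated subextension of the separable extension $K/K_0$ lifts to $\OO_w$ by Hensel's lemma. By saturation, $K$ lifts. Hence $\OO_w\cong K\oplus\nn$ as $\LO$-structures.

We claim that for every p.p.\ formula $\phi$ the sequence
$$0\to\phi(\OO_w)\to\phi(L)\to\phi(\PP)\to0$$
is exact. The formula $\phi(x)$ says that, for some $y$, each coordinate of $A(x,y)$ is zero or lies in $\OO$, as prescribed. A witness in $\PP$ is a zero of $A$, and it lifts to a zero in $L$ by Lemma \ref{normal}. This gives surjectivity. If $x\in\OO_w$ has a witness $y$ in $L$, then $A(0,y)$ vanishes in $\PP$. By the same lemma there is $y'\equiv y \pmod{\OO_w}$ with $A(0,y')=0$. Then $y-y'$ is a witness in $\OO_w$. This proves the claim.

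Writing $i$ for the index of a given pair, we obtain
\begin{equation}\label{index}
i(L)=i(K)\,i(\nn)\,i(\PP).
\end{equation}
By Lemma \ref{small} and Proposition \ref{polar}, the right side depends only on $b_L$. This proves the first assertion.

We have $\PP_K=0$, so $b_K=0$. Wild inertia is a normal pro-$p$ subgroup, so it acts trivially on every simple Galois module. By exactness, $b_L=0$ therefore holds if and only if $H(\PP,\F_p[G])=0$ for the group $G$ of every finite tame Galois extension $K'/K_0$. By Lemmas \ref{seq} and \ref{inv}, this says that the injection $\Br(K')[p]\to\Br(LK')[p]$ is onto. The case $L=K$ and local class field theory show that $\Br(K')[p]$ has order $p$.
\end{proof}

\section{Valued fields}

\subsection{Towers}

Let $k$ be a henselian subfield of $K$ that contains $K_0$ and has $p$-basis $t$. It is a model of $T$. A \emph{tower} over $k$ is a chain of rational function fields $k(s_0)\subseteq k(s_1)\subseteq\cdots$, where $s_n$ is a nonzero polynomial in $s_{n+1}$ without constant term. The $s_n$-adic valuations define a valuation $w$ of rank one on the union, with residue field $k$. The \emph{limit} of the tower is the henselization $L$ of this union. We equip it with the composite $v$ of $w$ and the valuation of $k$. The valuation ring of $w$ is then $\OO[1/t]$, in agreement with Section 2.

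Let $L^{\ur}=Lk^{\sep}$. Since $w$ has rank one, every element of $L$ is congruent modulo $\OO_w$ to an element of some $k[s_n^{-1}]$. The same holds for $L^{\ur}$, with $k^{\sep}$ in place of $k$. Call $a\in L^{\ur}$ \emph{ferocious} if $a=z^pa'$, where $w(z)<0$ and $a'$ is a unit whose residue is not a $p$-th power in $k^{\sep}$.

\begin{fact}[{\cite[Theorem 1.2]{Ku10}}]\label{defectless}
A valued field of characteristic $p$ is henselian and defectless if and only if it has no proper immediate separable algebraic extension and all its finite purely inseparable extensions are defectless.
\end{fact}

\begin{lem}\label{tower}
Suppose that
\begin{enumerate}[(i)]
\item $wL=\Q$,
\item $s_n\in k[s_{n+1}^p]$ for infinitely many $n$,
\item every element of every $k^{\sep}[s_n^{-1}]$ is congruent modulo $\wp(L^{\ur})$ to $0$ or to a ferocious element.
\end{enumerate}
Then $(L,v)\models T$, and $L$ has the same existential theory as $K$ in the language of rings with $t$.
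\end{lem}
\begin{proof}
The valuation $v$ is henselian with residue field $\F_p$. Its value group is an extension of $\Q$ by the convex subgroup $\Z$, hence a $\Z$-group. A composite of defectless valuations is defectless, and unramified base change preserves the defect. So it suffices to show that $(L^{\ur},w)$ is defectless.

By (ii), $t$ is a $p$-basis of $L^{\ur}$. It is also a $p$-basis of the residue field, so the purely inseparable extensions are defectless. By (i), the absolute Galois group of $L^{\ur}$ is pro-$p$. So a proper immediate separable extension would contain an immediate extension of degree $p$, generated by some $\theta$ with $\wp(\theta)=a$. All $w$-integral elements lie in $\wp(L^{\ur})$, so by (iii) we may take $a=z^pa'$ ferocious. Then the residue of $\theta/z$ is a $p$-th root of the residue of $a'$, a contradiction. Now Fact \ref{defectless} applies.

Finally, $L$ is a union of subfields of the fields $k((s_n))$. The henselian field $k$ is existentially closed in each of these \cite{Po}, and $K_0$ is existentially closed in $K$ \cite{Gr}.
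\end{proof}

\subsection{Prescribing the invariants}

In this subsection $k=K_0$. Let $V$ be a Galois module and let $A$ be the matrix of $M_V$. Writing $y=A^{-1}\sum t^iz_i^{(p)}$, we see that $H(\PP_L,V)$ is the cokernel on $\PP_L$ of the additive map
$$(z_0,\dots,z_{p-1})\mapsto A^{-1}\sum_{i<p} t^iz_i^{(p)}-z_0 .$$
Let $H_s(V)$ be the cokernel of the same map on polar parts of $k(s)$. It is generated by the terms $cs^{-i}$, for $c\in M_V$ and $i>0$, subject to additivity in $c$ and the relations $cs^{-pi}=C(c)s^{-i}$. Hence
$$H_s(V)=\bigoplus_{i>0,\ p\nmid i}M_V\,s^{-i},\qquad H(\PP_L,V)=\varinjlim_n H_{s_n}(V).$$

\begin{lem}\label{move}
Let $\beta=\sum_{i\le n}c_is^{-i}\in H_s(V)$, where all exponents are prime to $p$. Let $N$ be the $C$-stable subspace generated by $c_n$. For all large $q=p^r$, the following holds. Given $u\in k^\times$ and $d=\sum_{i\le n}d_i\tau^{-i}\in H_\tau(V)$ with all $d_i\in N$, there is $\varepsilon\in\tau k[\tau]$ such that the substitution $s=u\tau^q(1+\varepsilon)$ sends $\beta$ to
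$$\sum_{i\le n}C^r(u^{-i}c_i)\tau^{-i}+d .$$
\end{lem}
\begin{proof}
Each $C^j(kc_n)$ is a subspace, so $N=\sum_{j\le J}C^j(kc_n)$ for some $J$. Take $q\ge2np^J$ and write $d_i=\sum_{j\le J}C^j(\alpha_{ij}c_n)$. Define $\varepsilon$ by
$$-nu^{-n}\varepsilon\,\tau^{-nq}=\sum_{i,j}\alpha_{ij}\tau^{-ip^j}.$$
The order of $\varepsilon$ is at least $nq-np^J$. So $\varepsilon^2\tau^{-nq}$ is integral, and so is $\varepsilon\tau^{-iq}$ for $i<n$. The polar part of $\beta$ therefore becomes
$$\sum_iu^{-i}c_i\tau^{-iq}+\sum_{i,j}\alpha_{ij}c_n\tau^{-ip^j},$$
which has the stated class.
\end{proof}

Fix one simple Galois module in each isomorphism class, and let $V_1,\dots,V_m$ be among these, with repetitions allowed. Call elements $c_l\in M_{V_l}$ \emph{independent} if, for each $V$, those with $V_l=V$ are linearly independent over $\End V$. By Lemma \ref{katz} and semisimplicity, this holds if and only if $(c_1,\dots,c_m)$ generates $\bigoplus M_{V_l}$ as a $C$-stable subspace.

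For $c\neq 0$ and $q=p^r$, the set of $z\in k$ with $C^r(zc)=0$ is a proper $k^q$-subspace of $k$. The fields $\End V$ are finite. So if the $c_l$ are independent, then so are the $C^r(zc_l)$ for all $z$ outside finitely many proper $k^q$-subspaces. As $k^q$ is infinite, such subspaces do not cover $k$.

\begin{proof}[Proof of Theorem \ref{real}]
Let $b$ be the given function. We build a tower step by step, writing $s$ for the current variable and $\tau$ for the next. Along the way we keep finitely many \emph{marked} classes $c_ls^{-1}\in H_s(V_l)$, with independent $c_l$. There are four kinds of task.

\smallskip
(a) \emph{Mark one more class for a given simple $V$.} This is possible because $M_V$ is infinite.

\smallskip
(b) \emph{Make a given $\beta\in H_s(V)$, with $V$ simple, an $\End V$-combination of marked classes.} Suppose that $\beta$ is not already such a combination. Let $c's^{-n}$ be its term with the largest pole. Apply Lemma \ref{move} to the tuple formed by $\beta$ and the marked classes.

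If $n>1$, then $N=M_V\oplus0$. If $n=1$, then $c'$ and the $c_l$ are independent, so $N$ is the whole space. In both cases $N\supseteq M_V\oplus0$. Choose $q$, then choose $u$ such that the $C^r(u^{-1}c_l)$ are independent. Finally choose $d$ with coefficients in $M_V\oplus 0$ so that $\beta$ is sent to $0$. The marked classes become $C^r(u^{-1}c_l)\tau^{-1}$.

\smallskip
(c) \emph{Divide $w(s)$ by a given prime $\ell\ne p$.} Substitute $s=s'^{\,\ell}$, so that the marked classes become $c_ls'^{\,-\ell}$. Apply Lemma \ref{move} to them. As $N$ is the whole space, we can send them to $c_l\tau^{-1}$.

\smallskip
(d) \emph{Ensure condition (iii) of Lemma \ref{tower} for a given $a\in k^{\sep}[s^{-1}]$.} Modulo $\wp$, we may assume that $a$ is zero, is ferocious, or has top term $\alpha s^{-i}$ with $p\nmid i$. Substitute $s=u\tau^p$, choosing $u$ such that the $C(u^{-1}c_l)$ are independent. In the third case we also require that $\alpha u^{-i}$ is not a $p$-th power. This excludes for $u^{-1}$ at most one more $k^p$-line, and it makes $a$ ferocious.

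\smallskip
All the fields involved are countable. So we can arrange to perform (a) exactly $b(V)$ times for each $V$, to perform (c) infinitely often for each $\ell$, and to perform (b) and (d) for the image of every element that arises at any stage. By Lemma \ref{tower} the limit $L$ is a model of $T$. The marked classes for $V$ are independent at every stage, and by (b) they span the direct limit. So they form a basis of $H(\PP_L,V)$, and $b_L=b$.
\end{proof}

\begin{corr}\label{cor}
\begin{enumerate}
\item $T$ has $2^{\aleph_0}$ completions, which differ already in $\LO$.
\item The $\LO$-theory of $\F_p((t))$ does not follow from $T$ and finitely many of its own sentences.
\item The set of $\LO$-sentences true in all models of $T$ is decidable.
\end{enumerate}
\end{corr}
\begin{proof}
There are infinitely many simple Galois modules. So (1) and (2) follow from Theorems \ref{ake} and \ref{real}, using compactness for (2).

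For (3), apply \eqref{index} both to $L$ and to a saturated extension of $K$. We find that each pair either has infinite index in all models, or has index
$$i(K)\prod_j|\End V_j|^{\,b_L(V_j)}.$$
The proof of Proposition \ref{polar} computes the alternative and the $V_j$. Lower bounds on $i(K)$ are decidable because the $\LO$-theory of $K$ is decidable \cite{On2}. By the Baur--Monk theorem, the truth of a given sentence therefore depends in a computable way on finitely many values $b_L(V)$, truncated at a computable bound. By Theorem \ref{real}, all combinations of these values occur, and we can check them one by one.
\end{proof}

\subsection{A model that interprets arithmetic}

The plan is as follows. We make the equation $y^p-y+tx^p=b$ have better and better approximate solutions, but no best one. We then ask for which scalars $c$ the approximations $cx$ serve an equation of the same shape. The set of such $c$ is definable, and we can prescribe it.

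Fix $X\subseteq\N$, and let $\mathcal A\subseteq\F_p[t]$ be the $\F_p$-span of
$$\{t^{pn}: n\in\N\}\cup\{t^{pn+1}: n\in X\}.$$
Let $\ell_n$ be the largest divisor of $(n+1)!$ that is prime to $p$, and put $N_n=\ell_0\cdots\ell_{n-1}$. Choose $\delta_n\in\{0,1\}$ such that, with $e_n=\delta_nN_n$, the $p$-adic integer $\sum_ne_np^n$ is irrational. This is possible because different choices give different sums. All the tails
$$\xi_j=\sum_{i\ge j}e_ip^{i-j}$$
are then irrational.

We first choose the field $k$. For a sequence $\mathbf x=(x_n)_{n\ge1}$ in $\F_p[t]$ and $c\in\F_p[[t]]$, put
$$y_j(c)=\sum_{n>j}t^{a(j,n)}(cx_n)^{p^{n-j}},\qquad a(j,n)=p^{n-j-1}+\sum_{j\le i<n}e_ip^{i-j}.$$
The series converges. It is additive in $c$, it satisfies $v(y_j(c))\ge p\,v(c)$, and
\begin{equation}\label{rec}
y_j(c)=t^{e_j}\bigl(y_{j+1}(c)^p+t(cx_{j+1})^p\bigr).
\end{equation}
Let $k$ be the set of elements of $K$ that are separably algebraic over the field generated by $t$ and all $y_j(a)$, for $j\ge0$ and $a\in\mathcal A$. It is a countable henselian field. By \eqref{rec} it has $p$-basis $t$.

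\begin{lem}\label{generic}
The sequence $\mathbf x$ can be chosen so that the following hold.
\begin{enumerate}
\item If $c_1,\dots,c_r\in k\cap\F_p[[t]]$ are linearly independent over $\F_p$, then for all large $J$ the elements $y_J(c_1),\dots,y_J(c_r)$ are algebraically independent over $\F_p(t)$.
\item If $c\in k\cap\F_p[[t]]$ and $y_j(c)\in k$ for some $j$, then $c\in\mathcal A$.
\end{enumerate}
\end{lem}
\begin{proof}
Whatever $\mathbf x$ is, \eqref{rec} gives the following description of elements $c_1,\dots,c_r$ of $k\cap\F_p[[t]]$. There is a finite tuple $\bar a$ from $\mathcal A$ such that, for all large $J$, each $c_i$ is a simple root of a polynomial over $\F_p[t][y_J(\bar a)]$. By Hensel's lemma, $c_i=g_i(y_J(\bar a))$, where $g_i$ is a Lipschitz function from a ball to $\F_p[[t]]$. This function is determined by the polynomial and by the choice of two balls. So it belongs to a countable family that does not depend on $\mathbf x$.

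Give $\F_p[t]$ the discrete topology, and give the set of sequences the product topology, which makes it a Baire space. Then $y_J(c)$ is continuous in $(c,\mathbf x)$. Fix $J$, $\bar a$, functions $g_1,\dots,g_r$ from the family, and $F\in\F_p[t][Y_1,\dots,Y_r]$. The set of those $\mathbf x$ for which all $g_i(y_J(\bar a))$ are defined and
$$F\bigl(y_J(g_1(y_J(\bar a))),\dots,y_J(g_r(y_J(\bar a)))\bigr)=0$$
is closed. Choose $\mathbf x$ outside the boundaries of these countably many closed sets.

(1) Suppose that $F\ne0$ vanishes at $\bar y=(y_J(c_i))_i$, where $J$ is large, and take $F$ of least total degree. Then $\mathbf x$ is an interior point of the corresponding closed set. So for all large $n$ the displayed equation survives when $x_n$ is replaced by $x_n+z$, for any $z\in\F_p[t]$.

Put $\zeta=z^{p^{n-J}}$ and let $z$ tend to $0$ $t$-adically. Then $y_J(\bar a)$ changes by $O(\zeta)$, and hence so does each $c_i$. Therefore $y_J(c_i)$ changes by
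$$t^{a(J,n)}c_i^{p^{n-J}}\zeta+O(\zeta^p).$$
Comparing terms of first order in $\zeta$ gives
$$\sum_i\frac{\partial F}{\partial Y_i}(\bar y)\,c_i^{p^{n-J}}=0\qquad\text{for all large }n.$$
The Moore determinant of the $c_i$ is nonzero, so all partial derivatives of $F$ vanish at $\bar y$. By minimality they are zero polynomials. Hence $F=\sum_{i<p}t^iF_i^p$ with $F_i\in\F_p[t][Y]$. As $t$ is a $p$-basis of $K$, every $F_i$ vanishes at $\bar y$. This contradicts minimality.

(2) By \eqref{rec}, there are linearly independent $a_1,\dots,a_m\in\mathcal A$ such that $c$ and $y_j(c)$ are algebraic over $\F_p(t,y_J(\bar a))$ for every $J$. By \eqref{rec} again, so is $y_J(c)$. By (1), $c$ lies in the span of the $a_i$.
\end{proof}

Fix such a sequence $\mathbf x$. Let $L$ be the limit of the tower over $k$ given by
$$s_n=t^{\delta_n}s_{n+1}^{p\ell_n},$$
and put $m_n=s_n^{-N_n}$. Then $m_{n+1}^p=t^{e_n}m_n$. We normalize $w$ so that $w(m_n)=-p^{-n}$.

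A \emph{term} is a product of a scalar and a negative power of some $s_n$. Two powers of the $s_n$ with the same value differ by a power of $t$. So the polar parts of $L$ and of $L^{\ur}$ are direct sums of lines of terms, with one line for each negative rational number.

\begin{lem}\label{model}
This tower satisfies the hypotheses of Lemma \ref{tower}.
\end{lem}
\begin{proof}
Conditions (i) and (ii) are clear. For (iii), we first show that a nonzero term $\alpha s_n^{-i}$, with $\alpha\in k^{\sep}$, cannot be a $p^h$-th power of a term for all $h$. Otherwise the same is true of its $N_n$-th power
$$\alpha^{N_n}m_n^i=\alpha^{N_n}t^{-iE_h}m_{n+h}^{ip^h},\qquad E_h=\sum_{j<h}e_{n+j}p^j .$$
Then $\alpha^{N_n}t^{-iE_h}$ is a $p^h$-th power in $k^{\sep}$, and hence in $k(\alpha)$. Let $v'$ be the normalized discrete valuation of $k(\alpha)$. We get $N_nv'(\alpha)=i\,v'(t)\,\xi_n$ in $\Z_p$, which contradicts the irrationality of $\xi_n$.

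Modulo $\wp$, a term is congruent to its $p$-th power. So a sum of terms is congruent to a sum of nonzero terms whose values lie in distinct orbits under multiplication by $p^{\Z}$. Extract $p$-th roots of each term for as long as possible. We obtain a sum of ferocious terms of distinct values, and such a sum is empty or ferocious.
\end{proof}

For $z\in L$, let $z[j]\in k$ be the coefficient of $m_j$ in the polar part of $z$. It vanishes for all large $j$, and $(z^p)[j]=t^{e_j}z[j+1]^p$. Put
$$P(x,y)=y^p-y+tx^p,\qquad b=y_0(1)\,m_0 .$$
We say that $(x,y)$ is an \emph{$h$-solution} for $b'\in L$ if $w(P(x,y)-b')\ge-p^{-h}$.

Since $t$ is not a $p$-th power in $k$, we have $w(P(x,y))=p\min\{w(x),w(y)\}$ whenever this minimum is negative. As $P$ is additive, two $h$-solutions for the same element differ by a pair of value at least $-p^{-h-1}$. In particular:
\begin{equation}\label{unique}
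\text{they have the same coefficients at }m_j\text{ for all }j\le h.
\end{equation}
For $c\in\mathcal A$, put
$$X_h=\sum_{1\le j\le h}x_jm_j,\qquad Y_h(c)=\sum_{1\le j\le h}y_j(c)m_j .$$
By \eqref{rec},
\begin{equation}\label{trunc}
P(cX_h,Y_h(c))=y_0(c)m_0-y_h(c)m_h .
\end{equation}
In particular $(X_h,Y_h(1))$ is an $h$-solution for $b$.

\begin{lem}\label{ideal}
We have $\nn=\{\pi\in L:\exists x,y\ \ \pi(P(x,y)-b)\in\OO\}$.
\end{lem}
\begin{proof}
The inclusion from left to right follows from \eqref{trunc}. For the other it suffices to show that $w(P(x,y)-b)<0$ for all $x,y$. If not, some $(x,y)$ is an $h$-solution for all $h$. By \eqref{unique}, $y[j]=y_j(1)$ for all $j\ge1$. But $y[j]=0$ for large $j$, whereas $y_j(1)\ne0$ for large $j$ by Lemma \ref{generic}(1).
\end{proof}

So $\nn$ is definable with the parameters $t$ and $b$, and the ring $\OO/\nn=k\cap\F_p[[t]]$ is interpretable. Let $\Theta(c)$ be the formula
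$$\exists b'\ \forall\pi\in\nn\ \exists x,y,y'\ \bigl(\pi(P(x,y)-b)\in\OO\ \wedge\ \pi(P(cx,y')-b')\in\OO\bigr).$$
It says that there is a $b'$ with the following property: for every $h$, some $h$-solution $(x,y)$ for $b$ gives an $h$-solution $(cx,y')$ for $b'$.

\begin{proposition}\label{define}
For $c\in\OO$, the formula $\Theta(c)$ holds if and only if $c\in\mathcal A+\nn$.
\end{proposition}
\begin{proof}
Write $c=c_0+\mu$ with $c_0\in k\cap\F_p[[t]]$ and $\mu\in\nn$. Fix $h_0$ with $w(\mu)\ge p^{-h_0-1}$. If $(x,y)$ is an $h$-solution for $b$ with $h\ge h_0$, then $\mu(x-X_{h_0})\in\OO_w$. Hence
$$P(cx,y')\equiv P(c_0x,y')+t(\mu X_{h_0})^p\pmod{\OO_w}.$$
The last summand can be absorbed into $b'$, so $\Theta(c)$ is equivalent to $\Theta(c_0)$. We may therefore assume that $c=c_0$.

If $c\in\mathcal A$, then $b'=y_0(c)m_0$ works, by \eqref{trunc}.

Conversely, let $b'$ witness $\Theta(c)$, and choose $x,y,y'$ for each $h$. By \eqref{unique}, we have $x[j]=x_j$ for $1\le j\le h$, and the coefficient $\eta_j:=y'[j]\in k$ is the same for all $h\ge j$. For $j<h$, the coefficient of $m_j$ in $P(cx,y')-b'$ is zero. For all large $j$ we have $b'[j]=0$, and so
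$$\eta_j=t^{e_j}\bigl(\eta_{j+1}^p+t(cx_{j+1})^p\bigr).$$
By \eqref{rec}, the differences $d_j=\eta_j-y_j(c)\in K$ satisfy $d_j=t^{e_j}d_{j+1}^p$ for all large $j$. If such a $d_j$ were nonzero, the integer $v(d_j)$ would equal $\xi_j$ in $\Z_p$, which is impossible. So $y_j(c)=\eta_j\in k$. By Lemma \ref{generic}(2), $c\in\mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
By Lemmas \ref{tower} and \ref{model}, $L$ is a countable model of $T$ with the stated existential theory. By Proposition \ref{define}, $\mathcal A$ is a definable subset of the interpretable ring $\OO/\nn$. The elements of $\mathcal A$ that are $p$-th powers in this ring form the subring $\F_p[u]$, where $u=t^p$.

We finish as in \cite{RR}. An element $z\ne0$ of $\F_p[u]$ is a power of $u$ if and only if $u-1$ divides $z-1$ and $u$ divides every non-unit divisor of $z$. Identify $n\in\N$ with $u^n$. Then addition is given by the product in the ring. Moreover, $n$ divides $m$ if and only if $u^n-1$ divides $u^m-1$, and $n\in X$ if and only if $tu^n\in\mathcal A$. Multiplication on $\N$ is definable from addition and divisibility \cite{JR}. So $L$ interprets $(\N,+,\cdot,X)$.

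Finally, every theory that has a model interpreting $(\N,+,\cdot)$ with parameters is undecidable \cite{TMR}. This applies to all subtheories of $T$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} S. Anscombe and F.-V. Kuhlmann, \emph{Notes on extremal and tame valued fields}, J. Symb. Log. 81 (2016).
\bibitem{CGP} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.
\bibitem{DDP} P. Dellunde, F. Delon and F. Point, \emph{The theory of modules of separably closed fields 1}, J. Symb. Log. 67 (2002).
\bibitem{vdDK} L. van den Dries and F.-V. Kuhlmann, \emph{Images of additive polynomials in $\F_q((t))$ have the optimal approximation property}, Canad. Math. Bull. 45 (2002).
\bibitem{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.
\bibitem{Gr} M. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).
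\bibitem{Ho} W. Hodges, \emph{Model theory}, Cambridge University Press, 1993.
\bibitem{Ka} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.
\bibitem{KRS} M. Ketelsen, S. Ramello and P. Szewczyk, \emph{Definable henselian valuations in positive residue characteristic}, J. Symb. Log., to appear.
\bibitem{Ku01} F.-V. Kuhlmann, \emph{Elementary properties of power series fields over finite fields}, J. Symb. Log. 66 (2001).
\bibitem{Ku10} F.-V. Kuhlmann, \emph{A classification of Artin--Schreier defect extensions and characterizations of defectless fields}, Illinois J. Math. 54 (2010).
\bibitem{Ku25} F.-V. Kuhlmann, \emph{Model theory of tame valued fields and beyond: recent developments and open questions}, arXiv:2512.06386.
\bibitem{On1} G. Onay, \emph{Valued modules over skew polynomial rings I}, arXiv:1605.01221.
\bibitem{On2} G. Onay, \emph{$\F_p((X))$ is decidable as a module over the ring of additive polynomials}, arXiv:1806.03123.
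\bibitem{Po} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996).
\bibitem{JR} J. Robinson, \emph{Definability and decision problems in arithmetic}, J. Symb. Log. 14 (1949).
\bibitem{RR} R. M. Robinson, \emph{Undecidable rings}, Trans. Amer. Math. Soc. 70 (1951).
\bibitem{Ro} T. Rohwer, \emph{Valued difference fields as modules over twisted polynomial rings}, Ph.D. thesis, University of Illinois at Urbana-Champaign, 2003.
\bibitem{TMR} A. Tarski, A. Mostowski and R. M. Robinson, \emph{Undecidable theories}, North-Holland, 1953.
\end{thebibliography}

\end{document}
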